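\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\A{{\mathbb{A}}}
\def\PP{{\mathbb{P}}}
\def\sO{{\mathcal{O}}}
\def\Spec{{\mathrm{Spec}\,}}
\def\Div{{\mathrm{div}}}
\def\Int{{\mathrm{Int}\,}}
\def\vol{{\mathrm{vol}}}
\def\Tr{{\mathrm{Tr}}}
\def\dlog{{\mathrm{dlog}\,}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{cl}{Claim}

\title[A cone theorem for Newton--Okounkov bodies]{A cone theorem for Newton--Okounkov bodies\\ along subvarieties of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

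\begin{document}

\begin{abstract}
We prove an analogue of Mori's cone theorem for global Newton--Okounkov cones. It holds for every valuation of maximal rank on every normal quasi-projective variety, in every characteristic, and it assumes no finite generation. The $K$-negative extremal rays of the dual cone are rational and discrete, and each has length exactly one. The same is true for linear series restricted to a subvariety of any codimension. We also show, using Frobenius traces, that these rays survive reduction modulo almost all primes.
\end{abstract}

\maketitle

\section*{Introduction}

Restriction to a subvariety is the basic inductive tool of birational geometry. For a subvariety of higher codimension, Takagi \cite{Ta} proved a restriction formula for adjoint ideals. He enlarged the subvariety to a complete intersection and compared the two by means of the Frobenius map. His formula concerns one coherent ideal on a Gorenstein variety. Many of the remaining questions about the passage to characteristic $p$ concern instead a whole section ring, which is not known to be finitely generated. One example is the problem of Hara and Watanabe \cite[Problem 5.3.1]{HW} on singularities of strongly F-regular type that are not $\Q$-Gorenstein. Its projective form is due to Schwede and Smith \cite{SS}; see \cite{AA} for recent progress. We do not settle that problem. Our aim is to find a structure that the canonical divisor imposes on every section ring, and on each of its restrictions, and that is stable under reduction modulo $p$.

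The asymptotic behavior of a section ring is recorded by its Newton--Okounkov cone \cite{LM}, \cite{KK}. Little is known about the shape of such cones in general. They can be round \cite[Section 6]{LM}, even on a Fano variety \cite{KLM}. Facets at lattice distance one from a distinguished point have been found for flag varieties, under hypotheses of finite generation and saturation or in the presence of a cluster structure \cite{St}, \cite{FH}. We show that this is part of a general phenomenon.

Let $X$ be a normal quasi-projective variety over an algebraically closed field. Let $D=D_1+\dots+D_c$ be a sum of $c\ge 0$ effective divisors, and let $Z$ be a component of $D_1\cap\dots\cap D_c$ of codimension $c$. We assume that $X$ is smooth and that the intersection is reduced at the generic point of $Z$. Every subvariety that meets the smooth locus arises in this way, and $Z=X$ when $c=0$. Fix a finitely generated group $\Lambda$ of Weil divisors containing $K_X$, the $D_i$ and an ample divisor. Fix also a valuation $\nu$ of $k(Z)$ with value group $\Z^d$, where $d=\dim Z$, for instance the valuation of a flag. The \textit{global Newton--Okounkov cone} $C\subseteq \Lambda_\R\times\R^d$ is the closed convex cone spanned by the vectors
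$$(L,\nu(s|_Z)),\qquad L\in\Lambda,\quad s\in H^0(X,L),\quad s|_Z\neq 0 .$$
The Poincar\'e residue determines a lattice point $\kappa$ lying over $-(K_X+D)$ (see Section 3). When $Z=X$ and $\nu$ comes from a flag at a smooth point, $\kappa=(-K_X;1,\dots,1)$. We call a linear form $\ell$ \textit{$(K_X+D)$-negative} if $\ell(\kappa)>0$.

\renewcommand{\themainthm}{3.1}
\begin{mainthm}
Every $(K_X+D)$-negative extremal ray of the dual cone $C^\vee$ is spanned by an integral linear form $\ell_j$ with $\ell_j(\kappa)=1$. These rays are discrete in the half-space $\{\ell(\kappa)>0\}$, and
$$C^\vee=C^\vee_{\kappa\le 0}+\sum_j \R_{\ge 0}\,\ell_j .$$
\end{mainthm}

No condition is imposed on the singularities or on the characteristic. When the value semigroup is finitely generated, the theorem is a form of adjunction: on the normalization of the associated toric degeneration, $1-\ell(\kappa)$ plays the role of a coefficient of the different, which is nonnegative. The point is that the statement survives when no degeneration exists, and that it then forces rationality.

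One consequence is a lower bound for the area of the rational facets of an individual body (Corollary \ref{area}). For example, let $L$ be an ample divisor on a smooth projective $X$ of dimension $d$. Then for \textit{every} flag, the rational facets of the Newton--Okounkov body of $L$ have total lattice area at least $-K_X\cdot L^{d-1}/(d-1)!$.

The cone $C$ involves infinitely many linear systems, so generic flatness does not compare it with the cones of the reductions modulo $p$. Nevertheless each of the inequalities $\ell_j\ge 0$ holds for all sections in all degrees modulo almost every prime (Theorem \ref{modp}).

The proof of Theorem \ref{main} uses neither vanishing theorems nor rational curves. We show that the restricted section ring is closed under Wronskians. The Wronskian of sections whose values fill a large unimodular simplex has a computable value. Placing a very flat simplex against the boundary of $C$ then gives the result.

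\section{Valuations and Wronskians}

In this section we prove the cone theorem for an abstract class of algebras.

Throughout, $k$ is an algebraically closed field. Let $K$ be a finitely generated extension of $k$ of transcendence degree $n\ge1$. A \textit{valuation of maximal rank} is a surjective valuation $\nu:K^\times\to\Z^n$, trivial on $k$, where $\Z^n$ carries any total group order. Its residue field is $k$.

Choose $x_1,\dots,x_n\in K$ whose values form the standard basis. By the generalized stability theorem \cite{Ku}, the valued field $k(x_1,\dots,x_n)$ is defectless. Its finite immediate extension $K$ therefore lies in its henselization. Hence the $x_i$ form a separating transcendence basis, and $K$ embeds in the field of Hahn series $\sum_{u\in\Z^n} a_u x^u$, with $\nu$ given by the lowest exponent. For the valuation of a flag, this is the expansion as an iterated Laurent series.

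Let $D^{(\alpha)}$ be the Hasse derivatives of $K$ with respect to $x$, and put $\partial_\alpha=x^\alpha D^{(\alpha)}$. Hasse derivatives extend uniquely to separable algebraic extensions. So they are computed termwise:
\begin{equation}\label{termwise}
\partial_\alpha\Big(\sum_u a_ux^u\Big)=\sum_u \binom{u}{\alpha}a_ux^u,\qquad \binom{u}{\alpha}=\prod_i\binom{u_i}{\alpha_i}.
\end{equation}
Write $\dlog x=\bigwedge_i dx_i/x_i$. For a nonzero rational $n$-form $\eta=h\,\dlog x$ we set $\nu(\eta)=\nu(h)$. By (\ref{termwise}) this does not depend on the choice of $x$.

For an integer $e\ge1$ put
$$N=\binom{n+e}{n},\qquad w=\frac{Ne}{n+1}=\binom{n+e}{n+1}.$$
Let $U\to T$ be a smooth morphism of relative dimension $n$. The sheaf of relative principal parts of order $e$ is locally free of rank $N$. It is filtered by the symmetric powers of $\Omega^1_{U/T}$, so its determinant is $\omega_{U/T}^{\otimes w}$.

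\begin{defn}\label{wronskian}
Let $\eta$ be a generator of $\omega_{U/T}$ and let $g_1,\dots,g_N\in\sO(U)$. The wedge product of the $e$-jets of the $g_j$ equals $W_\eta(g_1,\dots,g_N)\,\eta^{\otimes w}$ for a unique regular function $W_\eta(g_1,\dots,g_N)$, which we call the \textit{Wronskian}. Its formation commutes with base change on $T$.

Let $\eta$ be a nonzero rational $n$-form of $K$. A $k$-subalgebra $R\subseteq K$ is \textit{$\eta$-closed} if $W_\eta(g_1,\dots,g_N)\in R$ for all $e\geq 1$ and all $g_1,\dots,g_N\in R$.
\end{defn}

For $\eta=h\,\dlog x$ we have, up to sign,
\begin{equation}\label{formula}
W_\eta(g_1,\dots,g_N)=h^{-w}\det\big(\partial_\alpha g_j\big)_{|\alpha|\le e,\ 1\le j\le N}.
\end{equation}

Now let $R\subseteq K$ be a $k$-subalgebra with fraction field $K$. The semigroup $\Gamma=\nu(R\setminus 0)$ generates the group $\Z^n$. Let $C\subseteq\R^n$ be the closed convex cone that it spans, and put $\kappa=\nu(\eta)$. We use the following fact from the theory of Newton--Okounkov bodies.

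\begin{lem}[\textup{cf. \cite[Section 1]{KK}}]\label{semigroup}
If $Q\subseteq\Int C$ is compact, then $mQ\cap\Z^n\subseteq\Gamma$ for all large $m$.
\end{lem}

\begin{proof}
Choose a finitely generated subsemigroup $\Gamma'\subseteq\Gamma$ which generates $\Z^n$ and whose cone $C'$ contains $Q$ in its interior. By Khovanskii's theorem, $\Gamma'$ contains all lattice points of some translate of $C'$. This translate contains $mQ$ for large $m$.
\end{proof}

A \textit{unimodular simplex of size $t>0$} is the convex hull of points $b_0$, $b_0+t\beta_1$, \dots, $b_0+t\beta_n$, where $b_0\in\R^n$ and $\beta_1,\dots,\beta_n$ is a basis of $\Z^n$.

\begin{prop}\label{simplex}
Suppose that $R$ is $\eta$-closed. If $\Int C$ contains a unimodular simplex of size $t$ with barycenter $b$, then
$$b-\frac{t}{n+1}\,\kappa\in C.$$
\end{prop}

\begin{proof}
For large $m$ put $e=\lfloor mt\rfloor$, and choose $u\in\Z^n$ at bounded distance from $mb_0$. Consider the $N$ lattice points
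$$u_\gamma=u+\gamma_1\beta_1+\dots+\gamma_n\beta_n,\qquad \gamma\in\Z^n_{\ge0},\quad |\gamma|\le e .$$
By Lemma \ref{semigroup}, there are $g_\gamma\in R$ whose lowest term is $x^{u_\gamma}$.

\begin{cl}
The integer matrix $\big(\binom{u_\gamma}{\alpha}\big)_{|\alpha|,|\gamma|\le e}$ has determinant $\pm1$.
\end{cl}

\begin{proof}[Proof of Claim]
The polynomials $\binom{\cdot}{\alpha}$ with $|\alpha|\le e$ form a basis of the group of integer-valued polynomials of degree at most $e$. This group is preserved by affine automorphisms of $\Z^n$. So we may assume that $u_\gamma=\gamma$. The matrix is then triangular with ones on the diagonal.
\end{proof}

By the claim, (\ref{termwise}) and (\ref{formula}), the Wronskian of the $g_\gamma$ is nonzero in every characteristic, and its value is $\sum_\gamma u_\gamma-w\kappa$. This vector lies in $\Gamma$. Dividing it by $mN$ gives
$$\frac{u}{m}+\frac{e}{m(n+1)}\,(\beta_1+\dots+\beta_n-\kappa)\in C.$$
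Now let $m\to\infty$.
\end{proof}

Since $C$ has nonempty interior, the dual cone $C^\vee$ is the cone over a compact convex set, unless it is zero.

\begin{thm}\label{abstract}
Suppose that $R$ is $\eta$-closed. Then every extremal ray of $C^\vee$ which is positive on $\kappa$ is spanned by an integral linear form $\ell$ with $\ell(\kappa)=1$.
\end{thm}

\begin{proof}
Let $\ell$ span such a ray. Assume first that the ray is exposed, that is, $C^\vee\cap y^\perp=\R_{\ge0}\ell$ for some $y\in C$. By duality, the tangent cone of $C$ at $y$ is the half-space $\{\ell\ge0\}$. Hence, for any simplex $\sigma\subseteq\{\ell>0\}$, we have $y+\varepsilon\sigma\subseteq\Int C$ for small $\varepsilon>0$.

Let $\beta_1,\dots,\beta_n$ be a basis of $\Z^n$ with all $\ell(\beta_i)\ge0$. Take the simplex $\sigma$ with vertices $b_0$ and $b_0+\beta_i$, where $\ell(b_0)>0$. Apply Proposition \ref{simplex} to $y+\varepsilon\sigma$ and evaluate $\ell$. This gives
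$$(n+1)\ell(b_0)+\sum_i\ell(\beta_i)-\ell(\kappa)\ge0.$$
Since $\ell(b_0)$ can be arbitrarily small, we obtain
\begin{equation}\label{basis}
0<\ell(\kappa)\le \ell(\beta_1)+\dots+\ell(\beta_n).
\end{equation}

Any primitive vector $\beta_1$ with $\ell(\beta_1)>0$ extends to a basis with $0\le\ell(\beta_i)<\ell(\beta_1)$ for $i\ge2$. By (\ref{basis}), $\ell(\beta_1)\ge\ell(\kappa)/n$. Therefore the subgroup $\ell(\Z^n)\subseteq\R$ is discrete, and we may rescale $\ell$ so that $\ell(\Z^n)=\Z$. Now choose the basis with $\ell(\beta_1)=1$ and $\ell(\beta_i)=0$ for $i\ge2$. Since $\kappa$ is a lattice point, (\ref{basis}) gives $\ell(\kappa)=1$.

In general, normalize $\ell$ by $\ell(\kappa)=1$. By Straszewicz's theorem \cite[Theorem 1.4.7]{Sc}, every extreme point of a compact convex set is a limit of exposed points. So $\ell$ is a limit of forms $\ell'$ which span exposed rays and satisfy $\ell'(\kappa)=1$. These are integral by the first case. Hence so is $\ell$.
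\end{proof}

\begin{rem}\label{converse}
Theorem \ref{abstract} characterizes the cones of $\eta$-closed algebras. Let $C$ be a closed convex cone with nonempty interior, and let $\kappa$ be a lattice point, such that the conclusion of the theorem holds. Then $R=k[C\cap\Z^n]$ is $\eta$-closed for $\eta=x^\kappa\dlog x$.

To see this, note that the Wronskian of monomials $x^{u_j}\in R$ is a scalar multiple of $x^u$, where $u=\sum u_j-w\kappa$. Suppose that the scalar is nonzero, and let $\ell$ span an extremal ray of $C^\vee$. If $\ell(\kappa)\le0$, then clearly $\ell(u)\ge0$. If $\ell$ is integral with $\ell(\kappa)=1$, then $\eta$ generates the canonical sheaf of the smooth variety $\Spec k[x^v:\ell(v)\ge0]$. The Wronskian is regular on this variety, so again $\ell(u)\ge0$.
\end{rem}

\section{Restriction to subvarieties of higher codimension}

In this section we show that restricted rings of functions are closed under Wronskians and under Frobenius traces. As in \cite{Ta}, the subvariety is viewed as a component of a complete intersection.

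Let $V$ be a smooth variety of dimension $n+c$, with $n\geq 1$, carrying a nowhere vanishing top form $\Omega$. We do not assume that $V$ is affine or that $\sO(V)$ is finitely generated. Let $f_1,\dots,f_c\in\sO(V)$. Let $Y$ be a component of their zero scheme, of codimension $c$, along which this scheme is generically reduced. Then $f=(f_1,\dots,f_c):V\to\A^c$ is smooth on an open set $V^\circ$ which meets $Y$. The equation
$$df_1\wedge\dots\wedge df_c\wedge\eta_f=\Omega$$
defines a generator $\eta_f$ of $\omega_{V^\circ/\A^c}$. Its restriction $\eta$ to $Y$ is the residue of $\Omega/f_1\cdots f_c$. Let $R$ be the image of $\sO(V)\to k(Y)$.

\begin{prop}\label{closed}
The algebra $R$ is $\eta$-closed.
\end{prop}

\begin{proof}
Let $g_1,\dots,g_N\in\sO(V)$. The relative Wronskian $G=W_{\eta_f}(g_1,\dots,g_N)$ is regular on $V^\circ$, and it restricts on $Y$ to the Wronskian of the $g_j|_Y$. It suffices to prove that $G$ is regular on all of $V$. This is clear if $c=0$, so assume that $c\geq1$.

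The question is local, so we may assume that $V$ has \'etale coordinates $y_1,\dots,y_{n+c}$. Let $T$ be the affine space of $c\times(n+c)$ matrices $t=(t_{ij})$, and put $f_i^t=f_i+\sum_jt_{ij}y_j$. The morphism
$$(f^t,t):V\times T\longrightarrow\A^c\times T$$
is smooth wherever the matrix $(\partial f_i/\partial y_j+t_{ij})$ has rank $c$. The locus where the rank drops has codimension $n+1\ge2$. Outside this locus $\Omega$ again defines a generator of the relative canonical sheaf, and the relative Wronskian of the $g_j$ is a regular function. By normality it extends to a regular function $\widetilde G$ on $V\times T$. By base change, $\widetilde G|_{t=0}$ agrees with $G$ on $V^\circ$. Hence $G$ is regular.
\end{proof}

Suppose now that $k$ has characteristic $p>0$. Let $\Tr$ denote the trace of Frobenius on rational top forms \cite[Section 1.3]{BK}, and put $\varphi(g)=\Tr(g\eta)/\eta$ for $g\in k(Y)$. The proof of (1) below is the usual construction of maps compatible with a complete intersection. The proof of (2) is the lowest-term argument familiar from Frobenius splitting \cite{BK}, \cite{Kn} and from the computation of test ideals of monomial ideals \cite{HY}.

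\begin{prop}\label{trace}
In the above situation the following hold.
\begin{enumerate}
\item $\varphi(R)\subseteq R$.
\item Suppose that $R$ has fraction field $k(Y)$. Let $\nu$ be a valuation of maximal rank of $k(Y)$, and define $\Gamma$, $C$ and $\kappa$ as in Section $1$. If $u\in\Z^n$ and $u+\kappa\in\Int C$, then $u\in\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $g\in\sO(V)$, the function $\Tr\big((f_1\cdots f_c)^{p-1}g\,\Omega\big)/\Omega$ is regular on $V$. At a general point of $Y$, complete $f_1,\dots,f_c$ to local coordinates. The trace selects the monomials all of whose exponents are congruent to $-1$ modulo $p$. It follows that this function restricts to $\varphi(g|_Y)$ on $Y$.

(2) Write a nonzero $h\in k(Y)$ as $\sum_\alpha h_\alpha^p x^\alpha$ with $0\le\alpha_i<p$. Then $\Tr(h\,\dlog x)=h_0\,\dlog x$. The nonzero summands have values in distinct classes modulo $p\Z^n$. Thus if a form $\xi$ has $\nu(\xi)\in p\Z^n$, then $\Tr(\xi)$ is nonzero and has value $\nu(\xi)/p$.

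For large $q=p^a$, Lemma \ref{semigroup} gives $g\in R$ with $\nu(g)=q(u+\kappa)-\kappa$. Then $\Tr^a(g\eta)$ has value $u+\kappa$. So $\varphi^a(g)$, which lies in $R$ by (1), has value $u$.
\end{proof}

\section{The cone theorem and reduction modulo $p$}

In this section we apply the preceding results to section rings.

Let $X$ be a normal quasi-projective variety over $k$. Let $D_1,\dots,D_c$ be effective Weil divisors with sum $D$. Let $Z$ be a component of their intersection, of codimension $c$ and dimension $d$, at whose generic point $X$ is smooth and the intersection is reduced. Choose a nonzero rational top form $\theta$ on $X$ and put $K_X=\Div(\theta)$. Let $\Lambda$ be a finitely generated group of Weil divisors containing $K_X$, the $D_i$ and an ample divisor. Let $\nu:k(Z)^\times\to\Z^d$ be a valuation of maximal rank.

Since $\Lambda$ is free, we can choose local equations $e_L$ of the divisors $L\in\Lambda$ at the generic point of $Z$, with $e_{L+L'}=e_Le_{L'}$. For $s\in H^0(X,L)\subseteq k(X)$ write $s|_Z$ for the restriction of the function $se_L$. The \textit{restricted section ring} is
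$$R=\bigoplus_{L\in\Lambda}H^0(X,L)|_Z\,\tau^L\ \subseteq\ k(Z)[\Lambda].$$
Put
$$\Gamma=\{(L,\nu(s|_Z)) \mid L\in\Lambda,\ s\in H^0(X,L),\ s|_Z\ne0\},$$
and let $C\subseteq\Lambda_\R\times\R^d$ be the closed convex cone spanned by $\Gamma$. Let $\rho$ be the residue on $Z$ of the logarithmic form $\theta/e_{K_X+D}$, and set
$$\kappa=\big(-(K_X+D),\ \nu(\rho)\big)\in\Lambda\times\Z^d.$$
A different choice of the $e_L$ changes $C$ and $\kappa$ by one and the same lattice automorphism.

Suppose that $\nu$ comes from a flag at a point where $X$ and $Z$ are smooth, and that the $e_L$ are local equations at that point. Then $\nu(\rho)=(1,\dots,1)-\nu(\delta)$. Here $\delta$ is a local equation of the divisor cut out on $Z$ by the residual part of $D_1\cap\dots\cap D_c$. It is this divisor that enters the l.c.i.~defect ideal in \cite{Ta}.

\begin{thm}\label{main}
Every extremal ray of $C^\vee$ which is positive on $\kappa$ is spanned by a linear form $\ell_j:\Lambda\times\Z^d\to\Z$ with $\ell_j(\kappa)=1$. These rays are discrete in the half-space $\{\ell(\kappa)>0\}$, and
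$$C^\vee=C^\vee_{\kappa\le 0}+\sum_j \R_{\ge 0}\,\ell_j,\qquad\text{where } C^\vee_{\kappa\le0}=\{\ell\in C^\vee\mid\ell(\kappa)\le0\}.$$
\end{thm}

\begin{proof}
Consider the torus bundle
$$V=\mathrm{Spec}_{X_{\rm reg}}\bigoplus_{L\in\Lambda}\sO(L)\chi^L$$
over the smooth locus of $X$. It is smooth. Since $X$ is normal, $\sO(V)=\bigoplus_L H^0(X,L)\chi^L$. The form
$$\Omega=\chi^{-K_X}\,\theta\wedge\dlog\chi$$
is regular and nowhere vanishing on $V$. Indeed, if $g$ is a local equation of $K_X$, then $g\chi^{-K_X}$ is a local unit on $V$, and $\theta/g$ is a local generator of $\omega_X$.

The functions $f_i=\chi^{D_i}\in\sO(V)$ define the inverse images of the $D_i$. The inverse image $Y$ of $Z\cap X_{\rm reg}$ is therefore as in Section 2. Put $\tau^L=(\chi^L/e_L)|_Y$. Then $k(Y)$ is the fraction field of $k(Z)[\Lambda]$, and the image of $\sO(V)$ in $k(Y)$ is $R$. Since $\Lambda$ contains an ample divisor, $R$ has fraction field $k(Y)$. Up to sign, the residue of $\Omega/f_1\cdots f_c$ is
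$$\eta=\tau^{-(K_X+D)}\,\rho\wedge\dlog\tau .$$

Choose a total group order on $\Lambda$ and order $\Lambda\times\Z^d$ lexicographically. Define a valuation of maximal rank of $k(Y)$ by
$$\widetilde\nu\Big(\sum_L g_L\tau^L\Big)=\min\{(L,\nu(g_L))\mid g_L\ne0\}.$$
Since $R$ is graded, $\widetilde\nu(R\setminus0)=\Gamma$. Moreover $\widetilde\nu(\eta)=\kappa$. The first assertion now follows from Proposition \ref{closed} and Theorem \ref{abstract}.

The rays are discrete because the $\ell_j$ are lattice points of the affine hyperplane $\{\ell(\kappa)=1\}$. The decomposition holds because a pointed closed convex cone is the sum of its extremal rays.
\end{proof}

\begin{eg}
In these examples we identify a divisor with its degree $m$.

(1) Let $Z=X$ be a smooth projective curve of genus $g$, and let $\nu$ be the order at a point. Then $C=\{0\le u\le m\}$ and $\kappa=(2-2g;1)$. The forms $u$ and $m-u$ take the values $1$ and $1-2g$ at $\kappa$.

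(2) Let $Z=X=\PP^2$, with the flag given by a smooth curve of degree $e$ and a point on it. The cone $C$ is defined by the forms $u_1$, $u_2$ and $em-e^2u_1-u_2$. Their values at $\kappa=(3;1,1)$ are $1$, $1$ and $3e-e^2-1$. The last number is positive only for $e=1,2$, and then it equals $1$.

(3) Let $Z=D\subseteq\PP^2$ be a cuspidal cubic, and let $\nu$ be the order at the cusp. Then $C=\{0\le u\le3m\}$. The residue has a double pole on the normalization, so $\kappa=(0;-1)$. The only $(K_X+D)$-negative extremal ray is spanned by $3m-u$.
\end{eg}

From now on we assume that $X$ is projective and that $d\ge1$. For $L$ in the interior of the image of $C$ in $\Lambda_\R$, the fiber $\Delta(L)\subseteq\R^d$ of $C$ over $L$ is a convex body, the restricted Newton--Okounkov body of $L$. Suppose that a facet $F$ of $\Delta(L)$ has a rational normal. Its \textit{lattice area} $\lambda(F)$ is its Euclidean area divided by the length of its primitive normal vector.

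\begin{cor}\label{area}
Let $L$ be as above.
\begin{enumerate}
\item Let $u\in\partial\Delta(L)$. If every nonzero $\ell\in C^\vee$ vanishing at $(L,u)$ is positive on $\kappa$, then $C$ is rational polyhedral near $(L,u)$.
\item Let $F$ run through the facets of $\Delta(L)$ cut out by the forms $\ell_j$ of Theorem \ref{main}. Then
$$\sum_F\lambda(F)\ \ge\ \frac{d}{dt}\Big|_{t=0^+}\vol_{\R^d}\,\Delta\big(L-t(K_X+D)\big).$$
If $X$ is smooth and $L$ is ample, the right-hand side equals $-(K_X+D)\cdot L^{d-1}\cdot Z/(d-1)!$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By compactness there is $\varepsilon>0$ such that every $\ell\in C^\vee$ vanishing at some point close to $(L,u)$ satisfies $\ell(\kappa)\ge\varepsilon\|\ell\|$. By Theorem \ref{main}, only finitely many extremal rays have this property, and they are rational.

(2) Write $\Delta=\Delta(L)$. For small $t>0$ put $\Delta_t=\{u\mid(L,u)+t\kappa\in C\}$. This is a translate of $\Delta(L-t(K_X+D))$.

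Almost every $u\in\partial\Delta$ has a unique outer unit normal $\mathbf n(u)$. Choose an extremal form $\ell=(\alpha,a)\in C^\vee$ vanishing at $(L,u)$. Since $L$ is an interior point of the image of $C$, we have $a\ne0$. Hence $\mathbf n(u)=-a/|a|$. The inequality $\ell\ge0$ on $C$ gives, for the support functions,
$$h_{\Delta_t}(\mathbf n(u))\le h_\Delta(\mathbf n(u))+t\,\ell(\kappa)/|a| .$$
The last term is nonpositive unless $\ell$ is a multiple of some $\ell_j$. In that case it is at most $t$ divided by the length of the primitive normal vector. There are only countably many $\ell_j$, so those that do not cut out a facet account for a null set. Integrating over $\partial\Delta$ gives the following bound for the mixed volume:
$$d\cdot V(\Delta_t,\Delta,\dots,\Delta)\le d\cdot\vol(\Delta)+t\sum_F\lambda(F).$$
By Minkowski's first inequality \cite[Section 7.2]{Sc}, the left-hand side is at least $d\cdot\vol(\Delta_t)^{1/d}\vol(\Delta)^{1-1/d}$. Letting $t\to0$ proves the inequality. The last assertion holds because $\vol\,\Delta(L)=L^d\cdot Z/d!$ for ample $L$ \cite{LM}, \cite{KK}.
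\end{proof}

We turn to reduction modulo $p$. Suppose that $k$ has characteristic zero, and that $\nu$ is the valuation of a flag at a smooth point of a birational model of $Z$. Spread out all the data over a finitely generated $\Z$-subalgebra $A\subseteq k$. After localizing $A$, every closed point $\mu\in\Spec A$ gives data of the same kind over the algebraic closure of its residue field, with the same lattice and the same point $\kappa$. We denote the corresponding semigroup and cone by $\Gamma_\mu$ and $C_\mu$.

\begin{thm}\label{modp}
In the above situation the following hold.
\begin{enumerate}
\item For each form $\ell_j$ of Theorem \ref{main} there is a dense open subset of $\Spec A$ on which $\ell_j$ spans an extremal ray of $C_\mu^\vee$.
\item For each $\varepsilon>0$ there is a dense open subset of $\Spec A$ on which every extremal form $\ell$ of $C_\mu^\vee$ with $\ell(\kappa)\ge\varepsilon\|\ell\|$ belongs to $C^\vee$.
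\end{enumerate}
\end{thm}

\begin{proof}
Fix $L\in\Lambda$. Choose a basis of $H^0(X,L)$ consisting of a basis of the kernel of restriction to $Z$, together with sections whose restrictions have distinct values. By generic base change, this basis reduces to a basis of the same kind, with the same values, for general $\mu$. Thus
\begin{equation}\label{onedegree}
\text{$\Gamma_\mu$ and $\Gamma$ have the same fiber over $L$ for general $\mu$.}
\end{equation}
The open set here depends on $L$.

Suppose that (1) or (2) fails on a dense set of closed points. The ring $A$ is countable. So this set contains a sequence $\mu_i$ which eventually leaves every proper closed subset of $\Spec A$. Write $C_i=C_{\mu_i}$.

\begin{cl}
The cones $C_i$ converge to $C$.
\end{cl}

\begin{proof}[Proof of Claim]
Let $C_\infty$ be the limit of a convergent subsequence. By (\ref{onedegree}), $C\subseteq C_\infty$. If the inclusion is strict, then $\Int C_\infty\setminus C$ is a nonempty open cone. It contains a lattice point $u$ together with $u+\kappa$. For large $i$ in the subsequence we have $u+\kappa\in\Int C_i$. By Proposition \ref{trace} (2), applied to the torus bundle in the proof of Theorem \ref{main}, $u\in\Gamma_{\mu_i}$. But $u\notin\Gamma$, which contradicts (\ref{onedegree}).
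\end{proof}

Fix $y\in\Int C$. By the claim, the compact convex sets $C_i^\vee\cap\{\ell(y)=1\}$ converge to $C^\vee\cap\{\ell(y)=1\}$. By Carath\'eodory's theorem, each extreme point of the limit is a limit of extreme points along a subsequence. Hence $\ell_j$ is a limit of extremal forms of the $C_i^\vee$ taking the value $1$ at $\kappa$. These forms are integral, by Theorem \ref{main} in positive characteristic. So they are eventually equal to $\ell_j$, and (1) cannot fail along the sequence.

For (2), normalize the forms in question by $\ell(\kappa)=1$. By Theorem \ref{main} they are lattice points of norm at most $1/\varepsilon$, so they lie in a fixed finite set. By the claim, a member of this set which does not belong to $C^\vee$ belongs to only finitely many of the $C_i^\vee$. So (2) cannot fail along the sequence either.
\end{proof}

When all extremal rays are $(K_X+D)$-negative, a single open subset of $\Spec A$ works in all degrees.

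\begin{cor}\label{interior}
In the situation of Theorem \ref{modp}, suppose that $\kappa\in\Int C$. Then $C$ is rational polyhedral, the restricted section ring $R$ is finitely generated, and
$$\Gamma_\mu=\Gamma=C\cap(\Lambda\times\Z^d)$$
for all closed points $\mu$ in a dense open subset of $\Spec A$.
\end{cor}

\begin{proof}
Since $\kappa\in\Int C$, the slice $C^\vee\cap\{\ell(\kappa)=1\}$ is compact. By Theorem \ref{main}, $C$ is defined by finitely many of the $\ell_j$. By (\ref{onedegree}), $C_\mu$ contains a fixed neighborhood of $\kappa$ for general $\mu$. The two parts of Theorem \ref{modp} now give $C_\mu=C$ on a dense open set.

If $u\in C$ is a lattice point, then $u+\kappa\in\Int C$. So $\Gamma_\mu=C\cap(\Lambda\times\Z^d)$ on this open set, by Proposition \ref{trace} (2). Applying (\ref{onedegree}) to one degree at a time gives the same description of $\Gamma$. In particular $\Gamma$ is finitely generated. The graded pieces of $R$ are finite-dimensional, so homogeneous elements whose values generate $\Gamma$ also generate $R$.
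\end{proof}

\begin{rem}
Theorem \ref{modp} leaves open the possibility of extremal rays of $C_\mu^\vee$ which are positive on $\kappa$ but approach the hyperplane $\kappa^\perp$ as the characteristic grows. For this reason it does not show that $\kappa\in\Int C$ whenever $\kappa\in\Int C_\mu$ for a dense set of $\mu$. That implication is a convex-geometric counterpart of the problem of Hara--Watanabe and Schwede--Smith, and we do not know whether it holds.
\end{rem}

\end{document}
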